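\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Dv}{\operatorname{div}}
\newcommand{\bS}{\mathbb S}
\newcommand{\Om}{\Omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\na}{\nabla}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\IQ}{\iint_Q}

\title[Viscous Gas Flows without Heat Conduction]
{Global solutions to the two-dimensional full compressible Navier--Stokes equations without heat conduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
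The flow of a viscous ideal gas with zero heat conductivity is studied in a bounded planar domain. The viscous heating is kept in the energy equation, and no cold pressure or radiation is added. A global variational weak solution that conserves the total energy is constructed for large data with vacuum. The constant viscosities and the adiabatic exponent are assumed to satisfy $\lambda\ge(3\gamma-5)\mu$. This covers every $\gamma\le5/3$ when $\lambda\ge0$, and air under Stokes' hypothesis.
\end{abstract}

\maketitle

\section{Introduction}

When a gas moves quickly compared with the diffusion of heat, as in many atmospheric and astrophysical flows, it is customary to neglect heat conduction. If viscosity is retained, internal friction is then the only source of entropy, and nothing smooths out the heat that it releases. For an ideal gas the equations of motion are
\begin{subequations}\label{ns}
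\begin{align}
&\rho_t+\Dv(\rho u)=0,\label{mass}\\
&(\rho u)_t+\Dv(\rho u\otimes u)+\na p=\Dv\bS,\label{mom}\\
&\mathcal E_t+\Dv\big((\mathcal E+p)u\big)=\Dv(\bS u).\label{ener}
\end{align}
\end{subequations}
Here $\rho$ is the density, $u$ the velocity, $p=R\rho\theta$ the pressure, $\theta$ the temperature, and
$$\mathcal E=\frac12\rho|u|^2+\frac p{\ga-1},\qquad \bS=\bS(\na u)=\mu(\na u+\na u^T)+\lambda\Dv u\,\mathbb I,$$
with constants $\ga>1$, $\mu$ and $\lambda$. We work in a bounded domain $\Om\subset\R^2$ and prescribe
\begin{equation}\label{ibc}
(\rho,\rho u,p)|_{t=0}=(\rho_0,m_0,p_0),\qquad u|_{\partial\Om}=0.
\end{equation}
For smooth flows, \eqref{ener} is equivalent to the thermal energy equation
\begin{equation}\label{therm}
p_t+\Dv(pu)+(\ga-1)p\Dv u=(\ga-1)\bS:\na u .
\end{equation}
Multiplication by $b'(p)$ gives its renormalized form
\begin{equation}\label{ren}
b(p)_t+\Dv(b(p)u)=\big(b(p)-\ga pb'(p)\big)\Dv u+(\ga-1)b'(p)\,\bS:\na u.
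\end{equation}
The choice $b(p)=p^{1/\ga}=\rho e^{s/\ga}$, where $s=\log(p/\rho^\ga)$, removes the term with $\Dv u$. This is the entropy balance, written for the potential temperature.

System \eqref{ns} has global solutions for large data in one dimension \cite{Li}, and for small smooth perturbations of a constant state in three dimensions \cite{DM}. In the presence of vacuum, smooth solutions can break down \cite{X,XY}. The multi-dimensional theory of weak solutions with large data has so far required a change of the model, in one of two ways. The first is to delete the heating term from \eqref{therm}, so that the entropy is transported; see Lions \cite{L}, Mich\'alek \cite{Mi}, and Maltese et al.\ \cite{M}. The second is to add heat conduction, together with a cold part of the pressure; see Feireisl \cite{F}, Feireisl--Novotn\'y \cite{FN}, Bresch--Desjardins \cite{BD}, Pokorn\'y--Sk\v r\'\i\v sovsk\'y \cite{PS} in the plane, and Hu--Wang \cite{HW} for magnetohydrodynamics. The recent advances of Hong--Peng--Zhu \cite{HPZ} and Yu \cite{Y} concern barotropic flows. To our knowledge, no global existence theorem for \eqref{ns} itself with general large data is known in more than one dimension. The purpose of this paper is to prove one in the plane.

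We start from the strategy of \cite{HW}, which goes back to \cite{F,L}. It combines the weak continuity of the effective viscous flux, the renormalization of the thermal energy equation, and the lower semicontinuity of the weighted dissipation. There, heat conduction makes the temperature compact. Here neither $p$ nor $\rho$ is known to be compact, and we do not prove that they are. The pressure enters the momentum and the energy linearly, so it is enough to show that its weak limit satisfies \eqref{ren} as an inequality. Let $\nu=2\mu+\lambda$ and let a bar denote a weak limit. Formally, the effective viscous flux gives
\begin{equation}\label{formal}
\overline{p\Dv u}-\overline p\,\Dv u=\frac1\nu\big(\overline{p^2}-\overline p^2\big)\le\overline{\bS:\na u}-\bS:\na u .
\end{equation}
Thus the work lost by an oscillating pressure is returned as heat.

There are two main difficulties. First, the energy bounds $p$ only in $L^1$, and $p$ may concentrate where $\rho$ is small. We exclude this with convex test functions, following Serre's compensated integrability \cite{S} and its viscous version in \cite{HPZ}. The estimates of those papers detect high density. Our addition is to let a power of $p$ play the role of the density, by means of \eqref{ren}. Second, the terms in \eqref{formal} need not be finite, and the shear part of the heating is a nonlocal function of the pressure. We construct special renormalizing functions for which the compensation survives truncation. This is where the restriction on the viscosities enters. Related comparisons of the two defects in \eqref{formal} appear in Bresch--Burtea \cite{BB}, and the use of the flux identity at the level of Young measures is close to \cite{Y}.

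Section 2 contains the definition of solutions and the main theorem. Section 3 gives the a priori estimates and their consequences. In Section 4 we solve a system with artificial diffusion. In Section 5 we remove the diffusion and prove the theorem.

\section{Variational Formulation and Main Result}

Fix $T>0$ and put $Q=(0,T)\times\Om$ and $q=\frac{2\ga}{2\ga-1}$. We write $L^rL^s$ for $L^r(0,T;L^s(\Om))$. We say that $f_t+\Dv V\ge h$ \emph{with datum} $f_0$ if
$$\IQ(f\varphi_t+V\cdot\na\varphi+h\varphi)+\int_\Om f_0\,\varphi(0)\le0$$
for all nonnegative $\varphi\in C^1_c([0,T)\times\overline\Om)$, and similarly for equations. As in \cite{F,FN,HW}, the energy equation is replaced by a thermal inequality and a balance of the total energy.

\begin{Definition}\label{def}
A triple $(\rho,u,p)$ is a variational solution of \eqref{ns}--\eqref{ibc} in $Q$ if the following conditions hold.
\begin{itemize}
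\item $\rho,p\ge0$, $\ \rho\in L^\infty L^\ga$, $\ p,\rho|u|^2\in L^\infty L^1$, and $u\in L^2(0,T;W^{1,q}_0(\Om))$.
\item Equation \eqref{mass} holds with datum $\rho_0$. For all $\varphi\in C^1_c([0,T)\times\Om;\R^2)$,
$$\IQ\big(\rho u\cdot\varphi_t+(\rho u\otimes u+p\mathbb I-\bS):\na\varphi\big)+\int_\Om m_0\cdot\varphi(0)=0.$$
\item For every nondecreasing $\Gamma\in C^1([0,\infty))$ with compactly supported derivative,
\begin{equation}\label{d1}
\Gamma(p)_t+\Dv(\Gamma(p)u)\ge\big(\Gamma(p)-\ga p\Gamma'(p)\big)\Dv u+(\ga-1)\Gamma'(p)\,\bS:\na u
\end{equation}
with datum $\Gamma(p_0)$.
\item The entropy inequality
\begin{equation}\label{d2}
(p^{1/\ga})_t+\Dv(p^{1/\ga}u)\ge\frac{\ga-1}\ga\,p^{1/\ga-1}\,\bS:\na u
\end{equation}
holds with datum $p_0^{1/\ga}$, with the convention $\infty\cdot0=0$.
\item For a.e.\ $t\in(0,T)$,
\begin{equation}\label{d3}
\int_\Om\Big(\frac12\rho|u|^2+\frac p{\ga-1}\Big)(t)=E_0:=\int_\Om\Big(\frac{|m_0|^2}{2\rho_0}+\frac{p_0}{\ga-1}\Big).
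\end{equation}
\end{itemize}
\end{Definition}

\begin{Theorem}\label{mt}
Let $\Om\subset\R^2$ be a bounded smooth domain. Suppose that $\ga>1$, $\mu>0$, $\mu+\lambda>0$, and
\begin{equation}\label{visc}
\lambda\ge(3\ga-5)\mu .
\end{equation}
Let $\rho_0\ge0$, $p_0\in L^1(\Om)$, $m_0=0$ on $\{\rho_0=0\}$, $|m_0|^2/\rho_0\in L^1(\Om)$, and
\begin{equation}\label{data}
\rho_0^\ga\le C_0\,p_0\quad\text{for some }C_0>0.
\end{equation}
Then, for every $T>0$, the problem \eqref{ns}--\eqref{ibc} has a variational solution in $Q$. Moreover, $\rho^\ga\le C_0p$ a.e., and $p\in L^{r_0}(Q)$ with $r_0=1+\frac1{50\ga^2}$.
\end{Theorem}

\begin{Remark}
Condition \eqref{visc} does not involve the data. It holds for all $\ga\le5/3$ if $\lambda\ge0$, and for all $\ga\le13/9$, in particular for $\ga=7/5$, if $3\lambda+2\mu\ge0$. Condition \eqref{data} says that the initial entropy is bounded below.
\end{Remark}

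\begin{Remark}
A variational solution that is smooth up to the boundary solves \eqref{ns}. Indeed, \eqref{d1} gives \eqref{therm} with ``$\ge$''. By \eqref{d3} and the kinetic energy balance, the two sides have the same integral, so they are equal.
\end{Remark}

\begin{Remark}
The temperature is $p/(R\rho)$ on $\{\rho>0\}$. We do not claim that $p$ vanishes in vacuum, where the heating term still acts. Two cases are left open. One is the range in which \eqref{visc} fails; that condition is used only in Lemma \ref{ode}. The other is dimension three, where Lemma \ref{prod}(ii) would require $r>3/2$.
\end{Remark}

Throughout we set $\eta=\mu+\lambda$, $\nu=\mu+\eta$, and $w(G)=(G_{11}-G_{22},\,G_{12}+G_{21})$ for a $2\times2$ matrix $G$. Then
\begin{equation}\label{split}
\bS(G):G'=\mu\,w(G)\cdot w(G')+\eta\operatorname{tr}G\operatorname{tr}G' .
\end{equation}
Condition \eqref{visc} means that $a:=(\ga-1)\mu/\nu\le1/3$.

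\section{A Priori Estimates}

Consider first a smooth solution with $\rho,p>0$. The energy is conserved. Integrating \eqref{ren} with $b=p^{1/\ga}$ bounds the entropy production. Also, $(C_0p)^{1/\ga}-\rho$ is a supersolution of the continuity equation, so it stays nonnegative. Hence
\begin{equation}\label{ap}
\operatorname*{ess\,sup}_t\int_\Om(\rho|u|^2+p)+\IQ(1+p)^{1/\ga-1}\,\bS:\na u\le C,\qquad \rho^\ga\le C_0p .
\end{equation}
Let $\ga'=\ga/(\ga-1)$. The inequalities of H\"older, Korn and Sobolev give, for $r\ge1$ and $\frac1{q_r}=\frac12+\frac1{2\ga'r}$,
\begin{equation}\label{korn}
\|u\|^2_{L^{2\ga'r}(\Om)}\le C\|\na u\|^2_{L^{q_r}(\Om)}\le C\|1+p\|_{L^r(\Om)}^{1/\ga'}\int_\Om(1+p)^{1/\ga-1}\,\bS:\na u .
\end{equation}
Since $q_1=q$, the bounds \eqref{ap} imply
\begin{equation}\label{ap2}
\|\rho\|_{L^\infty L^\ga}+\|\na u\|_{L^2L^q}+\|u\|_{L^2L^{2\ga'}}\le C .
\end{equation}

The following variant of Lemma 5.1 in \cite{L} will be used in both limit passages. We call a sequence $f_n$ \emph{slow} if it is equi-integrable in $Q$, bounded in $L^\infty L^1$, and, for each $\varphi$ in a uniformly dense subset of $C_c(\Om)$, the functions $t\mapsto\int_\Om f_n\varphi$ are bounded in $BV(0,T)$ for large $n$.

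\begin{Lemma}\label{prod}
Let $(\rho_n,u_n,p_n)$ satisfy \eqref{ap} uniformly, and let $u_n\rightharpoonup u$ in $L^2(0,T;W_0^{1,q})$.
\begin{enumerate}
\item[(i)] If $f_n$ is slow, $f_n\rightharpoonup f$ in $L^1(Q)$, and $f_nu_n$ is equi-integrable, then $f_nu_n\rightharpoonup fu$ in $L^1(Q)$.
\item[(ii)] If $p_n$ is bounded in $L^r(Q)$ for some $r>1$, then $\rho_n|u_n|^2$ is equi-integrable in $Q$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) Let $[\,\cdot\,]_h$ denote mollification in $x$. By Helly's theorem, $[f_n]_h\to[f]_h$ in $L^1$ on compact sets at distance more than $h$ from $\partial\Om$. Truncate the components of $u_n$ at height $L$, call the result $v_n$, and let $v^L$ be a weak-$*$ limit of $v_n$. For $\varphi\in C_c^\infty(Q)$ and $M>0$,
$$\Big|\IQ f_n(\varphi v_n-[\varphi v_n]_h)\Big|\le C_{L,\varphi}\Big(\iint_{\{|f_n|>M\}}|f_n|+Mh\Big).$$
Hence $f_nv_n\rightharpoonup fv^L$. As $L\to\infty$, we have $v^L\to u$ in $L^1$, and $f_n(u_n-v_n)\to0$ in $L^1$ uniformly in $n$. This proves (i).

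(ii) Consider the times at which $\int_\Om\big(p_n^r+(1+p_n)^{1/\ga-1}\bS_n:\na u_n\big)\le M$. At these times $\rho_n$ is bounded in $L^{\ga r}$ and, by \eqref{korn}, $|u_n|^2$ is bounded in $L^{\ga'r}$. So $\rho_n|u_n|^2$ is bounded in $L^r(\Om)$. The other times have measure at most $C/M$, and they contribute at most $C/M$ to $\IQ\rho_n|u_n|^2$.
\end{proof}

\section{The Approximation Scheme and Approximation Solutions}

For $0<\ep<1$ we use the following regularization, of the type considered in \cite{GP}:
\begin{equation}\label{app}
\begin{cases}
\rho_t+\Dv J=0,\qquad J=\rho u-\ep\na\rho,\\
(\rho u)_t+\Dv(u\otimes J)+\na p=\Dv\bS,\\
p_t+\Dv(pu)+(\ga-1)p\Dv u=\ep\Delta p+(\ga-1)\bS:\na u.
\end{cases}
\end{equation}
Here $(\Dv(u\otimes J))_i=\partial_j(u_iJ_j)$. We impose $u=0$ and $\partial_{\bf n}\rho=\partial_{\bf n}p=0$ on $\partial\Om$.

To prepare the data, cut off $(\rho_0,p_0)$ near $\partial\Om$, mollify, and take a convex combination with $(1,1/C_0)$. These operations preserve \eqref{data}. They give smooth positive functions, constant near $\partial\Om$, with $\rho_{0,\ep}\to\rho_0$ in $L^\ga$ and $p_{0,\ep}\to p_0$ in $L^1$. Choose $u_{0,\ep}\in C_c^\infty(\Om)$ such that $\sqrt{\rho_{0,\ep}}\,u_{0,\ep}\to m_0/\sqrt{\rho_0}$ in $L^2$. The corresponding energies $E_{0,\ep}$ tend to $E_0$.

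Let $\cB$ be the class of nonnegative, nondecreasing, concave functions $b\in C^1([0,\infty))$ such that, for some $C$,
$$b(\xi)\le C(1+\xi)^{1/\ga},\qquad|b(\xi)-\ga\xi b'(\xi)|\le C(1+\xi)^{1/(4\ga)} .$$
Concavity gives $\xi b'\le b$, so $b'\le C(1+\xi)^{1/\ga-1}$. By \eqref{ap} and \eqref{ap2}, both $b(p)u$ and $(b-\ga pb')\Dv u$ are bounded in $L^r(Q)$ for some $r>1$.

\begin{Proposition}\label{papp}
For each $\ep$ there is a triple $(\rho,u,p)$ with the following properties, where the constants do not depend on $\ep$.
\begin{itemize}
\item The first two equations of \eqref{app} hold with their initial data, in the sense of Definition \ref{def}. The energy equals $E_{0,\ep}$ for a.e.\ $t$.
\item The estimates \eqref{ap} and \eqref{ap2} hold, and
\begin{equation}\label{epsb}
\ep\IQ\big(|\na\sqrt\rho|^2+|\na p^{1/(2\ga)}|^2+p^{1+1/\ga}\big)\le C .
\end{equation}
\item For every $b\in\cB$, with datum $b(p_{0,\ep})$,
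\begin{equation}\label{epsr}
b(p)_t+\Dv\big(b(p)u-\ep\na b(p)\big)\ge(b-\ga pb')\Dv u+(\ga-1)b'\,\bS:\na u .
\end{equation}
The left-hand side is a measure on $(0,T)\times\overline\Om$ of total variation at most $C_b$.
\end{itemize}
\end{Proposition}

\begin{proof}
Take increasing finite-dimensional spaces $Y_N\subset C_c^\infty(\Om)$ whose union is dense in $C_c^1(\Om)$ for the $C^1$ norm, with $u_{0,\ep}\in X_1$, where $X_N=Y_N^2$. Given $u\in C([0,T'];X_N)$, the first and third equations of \eqref{app} are linear parabolic problems with positive strong solutions. The usual contraction argument \cite[Chapter 7]{F} then solves the momentum equation, projected on $X_N$, for a short time.

Testing that equation with $u$ and integrating the third equation shows that the energy is conserved. For smooth $b$, the identity \eqref{ren} holds with the additional terms
$$\ep\Delta b(p)-\ep b''(p)|\na p|^2$$
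on the right. This gives \eqref{epsr} for concave $b$. The choice $b=p^{1/\ga}$ gives the bound on the dissipation in \eqref{ap} and the second bound in \eqref{epsb}. It also shows that $(C_0p)^{1/\ga}-\rho$ is a supersolution of the first equation, so $\rho^\ga\le C_0p$. Now \eqref{ap2} bounds $u$ in $L^2(0,T';X_N)$. Hence $\rho$ is bounded away from zero, the energy bounds $u$ in $L^\infty(0,T';X_N)$, and the solution extends to $[0,T]$.

The third bound in \eqref{epsb} follows from the planar inequality
$$\|v\|_{L^{2\ga+2}}^{2\ga+2}\le C\|v\|_{L^{2\ga}}^{2\ga}\|v\|_{H^1}^2,\qquad v=p^{1/(2\ga)}.$$
For the first, let $H=\rho\log(p/\rho^\ga)$. Then $-C\rho\le H\le\ga p^{1/\ga}$ and $\rho H_\rho+\ga pH_p=H$. Therefore
$$\frac d{dt}\int_\Om H\ge\ep\int_\Om\rho\big(\ga|\na\log\rho|^2-2\na\log\rho\cdot\na\log p+|\na\log p|^2\big)\ge4\ep(\ga-1)\int_\Om|\na\sqrt\rho|^2 .$$

The difference of the two sides of \eqref{epsr} is a nonnegative measure. Testing with functions of $t$ bounds its mass, and this gives the bound $C_b$. The same argument applies after the limit below.

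Let $N\to\infty$ along a subsequence. The Aubin--Lions lemma \cite{Si}, applied to $\rho_N$ and to $(1+p_N)^{1/(4\ga)}$, gives $\rho_N\to\rho$ and $p_N\to p$ a.e. The sequences $\rho_N$ and $\rho_Nu_N$ are slow, and $p_N$ is bounded in $L^{1+1/\ga}$. By Lemma \ref{prod}, $\rho_Nu_N\rightharpoonup\rho u$ and $\rho_Nu_N\otimes u_N\rightharpoonup\rho u\otimes u$ in $L^1(Q)$. It follows that $\sqrt{\rho_N}u_N\to\sqrt\rho\,u$ strongly in $L^2(Q)$. This identifies the limit of
$$u_N\otimes\na\rho_N=2\sqrt{\rho_N}u_N\otimes\na\sqrt{\rho_N}.$$
Thus the first two equations and the energy equality pass to the limit. Finally, $\sqrt{b'(p_N)}\to\sqrt{b'(p)}$ boundedly a.e. Weak lower semicontinuity, as in \cite[Lemma 4.1]{HW}, yields \eqref{epsr} and the estimates.
\end{proof}

We record two consequences of \eqref{epsb}. With $j=\ep\na\rho$,
\begin{equation}\label{small}
\IQ\frac{|j|^2}\rho\le C\ep,\qquad\text{and}\qquad\ep^2\IQ|\na f(p)|^2\le C_f\,\ep
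\end{equation}
whenever $f\in\cB$ satisfies $f\le C(1+\xi)^{1/(4\ga)}$. Also, $\ep\na b(p)\to0$ in $L^1(Q)$ as $\ep\to0$, for every $b\in\cB$.

\section{The Limit of Vanishing Artificial Diffusion}

\subsection{Refined pressure estimates}

We first construct the test functions. The next lemma is a space-time version of the barycentric construction in \cite{HPZ}, which rests on \cite{GJ}. Our proof uses Gangbo's variation \cite{G}. Let $B$ be the closed unit ball of $\R^3$, and let $D$ denote the gradient in $\R^3$.

\begin{Lemma}\label{cvx}
Let $A\subset\R^3$ be bounded and measurable with $|A|>0$, and let $M$ be a symmetric positive definite matrix. There is a convex $\Phi\in C^{1,1}(\R^3)$ with $|D\Phi|\le1$ and $0\le D^2\Phi\le M$ such that, a.e.\ in $A$,
$$\det D^2\Phi\ge|B|/|A|\qquad\text{or}\qquad\det(M-D^2\Phi)=0 .$$
\end{Lemma}

\begin{proof}
For $h\in C(B)$ define
$$h^*(y)=\max_{e\in B}\big(y\cdot e-h(e)\big),\qquad\Phi_h(z)=\min_y\Big(h^*(y)+\tfrac12M(z-y)\cdot(z-y)\Big).$$
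This Moreau envelope is convex and $C^{1,1}$, with $0\le D^2\Phi_h\le M$. The minimum is attained at $y(z)=z-M^{-1}D\Phi_h(z)$, and $D\Phi_h(z)\in\partial h^*(y(z))\subset B$.

We minimize
$$I(h)=\frac1{|A|}\int_A\Phi_h+\frac1{|B|}\int_Bh.$$
This functional is continuous and invariant under the addition of constants. Let $K=\overline A+M^{-1}B$ and $\tilde h(e)=\max_{y\in K}(y\cdot e-h^*(y))$. Then $\tilde h\le h$, and $\tilde h^*\le h^*$ on $K$, so $I(\tilde h)\le I(h)$. The functions $\tilde h$ are uniformly Lipschitz, so a minimizer $h$ exists. Put $\Phi=\Phi_h$.

Let $Z$ be the null set where $h^*$ is not differentiable. By the area formula, $\det Dy=0$ a.e.\ on $y^{-1}(Z)$. This is the second alternative.

For $z\in A'=A\setminus y^{-1}(Z)$, the maximum defining $h^*(y(z))$ is attained only at $D\Phi(z)$. Let $0\le\zeta\in C(B)$ and $\tau>0$. Then
$$\Phi_{h+\tau\zeta}(z)-\Phi(z)\le(h+\tau\zeta)^*(y(z))-h^*(y(z))\le0 .$$
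On $A'$, the middle expression divided by $\tau$ tends boundedly to $-\zeta(D\Phi(z))$ as $\tau\to0$. Minimality gives
$$\frac1{|A|}\int_{A'}\zeta(D\Phi)\le\frac1{|B|}\int_B\zeta.$$
Hence, for compact $E\subset A'$, we have $|E||B|/|A|\le|D\Phi(E)|\le\int_E\det D^2\Phi$. This is the first alternative.
\end{proof}

\begin{Proposition}\label{pres}
The pressures in Proposition \ref{papp} are bounded in $L^{r_0}(Q)$, uniformly in $\ep$.
\end{Proposition}

\begin{proof}
All fluxes in \eqref{app} and \eqref{epsr} are integrable, so Lipschitz test functions with compact support are admissible. Write $J=\rho v$, with $v=u$ in vacuum. We will use that
\begin{equation}\label{pol}
Pe\cdot e'\ge-\tfrac14P(e-e')\cdot(e-e')\quad\text{for symmetric }P\ge0 .
\end{equation}

\emph{Step 1: the boundary.} Let $d=\operatorname{dist}(\cdot,\partial\Om)$. Fix a cutoff $\chi_0$ that equals $1$ near $\partial\Om$ and is supported where $d$ is smooth. For small $\ell>0$, test the momentum equation with
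$$\psi(t)\,\chi_0\min\{(d-\tau)_+/\ell,1\}\,\na d,$$
and let $\tau\to0$ and $\psi\nearrow1$ with $\int|\psi'|\le2$. The gradient of the limiting field is $\ell^{-1}1_{\{d<\ell\}}\na d\otimes\na d+O(1)$. By \eqref{pol}, $\rho(u\cdot\na d)(v\cdot\na d)\ge-|j|^2/(4\rho)$. Hence, by \eqref{ap2} and \eqref{small},
$$\iint_{\{d<\ell\}}p\le C\Big(\ell+\ep+\iint_{\{d<\ell\}}|\bS|\Big)\le C(\ep+\ell^{1/(2\ga)}).$$
Let $Q_\ell=(\ell,T-\ell)\times\{d>\ell\}$. Since $p$ is bounded in $L^\infty L^1$, we obtain
\begin{equation}\label{layer}
\iint_{Q\setminus Q_\ell}p\le C(\ep+\ell^{1/(2\ga)}).
\end{equation}

\emph{Step 2: the interior.} For large $k$ let $A_k=\{k<p\le2k\}$, so that $|A_k|\le C/k$. We may assume $|A_k|>0$. Put $\Lambda=k^{1/(12\ga)}$. Apply Lemma \ref{cvx} in the variables $(t,x)$, with $A=A_k$ and $M=\operatorname{diag}(k\Lambda,\Lambda,\Lambda)$.

Let $f=(1+p)^{1/(4\ga)}$ and $v_f=u-\ep\na f/f$. By Proposition \ref{papp}, $f_t+\Dv(fv_f)$ is a bounded measure. Choose $\chi\in C_c^\infty(Q)$ with $0\le\chi\le1$, $\chi=1$ on $Q_\ell$, and $|D\chi|\le C/\ell$. Test the equations for $\rho$ and $f$ with $\chi\Phi_t$, and the momentum equation with $\chi\na\Phi$. The sum is
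$$\IQ\chi\Big(\rho\,D^2\Phi(1,u)\cdot(1,v)+f(\Phi_{tt}+v_f\cdot\na\Phi_t)+p\Delta\Phi-\bS:\na^2\Phi\Big)\le\frac C\ell .$$
By \eqref{pol}, the first term in the bracket is at least $-\Lambda|j|^2/(4\rho)$. By convexity,
$$\Phi_{tt}+v_f\cdot\na\Phi_t\ge\tfrac12\Phi_{tt}-\tfrac12\na^2\Phi\,v_f\cdot v_f .$$
For a.e.\ $t$ we have $\int_\Om\Delta\Phi\le C$ and $0\le\na^2\Phi\le\Lambda$, so $\|\na^2\Phi(t)\|_{L^{q'}}\le C\Lambda^{1/q}$. The function $|\bS|+f|u|^2$ is bounded in $L^1L^q$, because $\frac1{4\ga}+\frac1{\ga'}\le\frac1q$. With \eqref{small}, we arrive at
\begin{equation}\label{gain}
\iint_{Q_\ell}\Big(\frac f2\Phi_{tt}+p\Delta\Phi\Big)\le C\big(\ell^{-1}+\ep\Lambda+\Lambda^{1/q}\big).
\end{equation}

The integrand is nonnegative, and we claim that it is at least $ck\Lambda$ a.e.\ on $A_k$. In the first alternative of Lemma \ref{cvx}, the arithmetic-geometric mean inequality and Hadamard's inequality bound it below by
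$$3\big(\tfrac12fp^2\det D^2\Phi\big)^{1/3}\ge ck\Lambda.$$
In the second alternative, $M^{-1/2}D^2\Phi\,M^{-1/2}$ has the eigenvalue $1$. So $\Phi_{tt}+k\Delta\Phi\ge k\Lambda$, and the claim follows from $f\ge1$ and $p>k$.

Take $\ell=\Lambda^{-1/2}$ in \eqref{layer} and \eqref{gain}. Then
$$k|A_k|\le C\big(\ep+k^{-1/(48\ga^2)}\big).$$
On the other hand, \eqref{epsb} gives $k|A_k|\le C\ep^{-1}k^{-1/\ga}$. Use the first bound if $\ep\le k^{-1/(2\ga)}$ and the second otherwise. In both cases $k|A_k|\le Ck^{-1/(48\ga^2)}$. Summation over dyadic $k$ ends the proof.
\end{proof}

\subsection{Mass, momentum and energy}

Let $\ep_n\to0$, and denote the approximate solutions by $(\rho_n,u_n,p_n)$. Since $r_0\le q$, both $p_n$ and $\na u_n$ are bounded in $L^{r_0}(Q)$. Along a subsequence, $(\rho_n,u_n,p_n)\rightharpoonup(\rho,u,p)$. The sequences $\rho_n$ and $\rho_nu_n$ are slow, so Lemma \ref{prod} gives
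\begin{equation}\label{conv}
\rho_nu_n\rightharpoonup\rho u,\qquad\rho_nu_n\otimes u_n\rightharpoonup\rho u\otimes u\qquad\text{in }L^1(Q).
\end{equation}
By \eqref{small}, $j_n$ and $u_n\otimes j_n$ tend to zero in $L^1$. Hence the limit satisfies \eqref{mass}, \eqref{mom} and \eqref{d3}, with the prescribed data. Convexity gives $\rho^\ga\le C_0p$. It remains to prove \eqref{d1} and \eqref{d2}.

We may assume that $(p_n,\na u_n)$ generates a Young measure. We denote its variables by $(\xi,G)$ and its expectation at a point $(t,x)$ by $\av\cdot$. Thus $\av\xi=p$ and $\av G=\na u$. From now on, $D=\operatorname{tr}G$ and $w=w(G)$, and functions inside $\av\cdot$ are evaluated at $\xi$. By Fatou's lemma for Young measures,
\begin{equation}\label{Sig}
\Sigma:=\av{(1+\xi)^{1/\ga-1}\,\bS(G):G}\in L^1(Q).
\end{equation}
The inequalities of Cauchy--Schwarz and Jensen give $(1+p)^{1/\ga-1}\bS(\na u):\na u\le\Sigma$.

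For $b\in\cB$ the sequence $b(p_n)$ is slow. So Lemma \ref{prod} and Fatou's lemma turn \eqref{epsr} into
\begin{equation}\label{mean}
\av b_t+\Dv(\av bu)\ge\cN(b):=\av{(b-\ga\xi b')D}+(\ga-1)\av{b'(\mu|w|^2+\eta D^2)},
\end{equation}
with datum $b(p_0)$. Here $\cN(b)\in L^1(Q)$.

\subsection{The effective viscous flux}

We need a quantitative bound for the operator $\mathcal Th=w(\na^2\Delta^{-1}h)=(\mathcal T_1h,\mathcal T_2h)$ on $\R^2$. For real $h$ this is the Beurling transform, up to conjugation.

\begin{Lemma}\label{beur}
For $r\ge2$ we have $\|\mathcal Th\|_{L^r}^2\le18^{\,r-2}\|h\|_{L^r}^2$.
\end{Lemma}

\begin{proof}
Nazarov and Volberg \cite{NV} proved that $\|\mathcal T_1h\|_{L^r}\le(r-1)\|h\|_{L^r}$ for $r\ge2$ and complex-valued $h$. Here $\mathcal T_1$ is the multiplier with symbol $(\zeta_1^2-\zeta_2^2)/|\zeta|^2$. We average over rotations, as in \cite{DV}. Each operator $\cos\alpha\,\mathcal T_1+\sin\alpha\,\mathcal T_2$ is a rotation of $\mathcal T_1$, and
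$$|\mathcal Th|^2=\frac1\pi\int_0^{2\pi}|\cos\alpha\,\mathcal T_1h+\sin\alpha\,\mathcal T_2h|^2\,d\alpha .$$
Hence $\|\mathcal Th\|_{L^r}^2\le2(r-1)^2\|h\|_{L^r}^2$, which suffices for $r\ge4$. Moreover, $\mathcal T$ is an isometry on $L^2$. For $2\le r\le4$, the Riesz--Thorin theorem gives the constant $18^{2(r-2)/r}\le18^{r-2}$.
\end{proof}

Set $\beta=(r_0-1)/(2r_0)<1/(4\ga)$. Let $f\in\cB$ satisfy $f\le C(1+\xi)^\beta$. Let $\phi_n(t)$ be the Newtonian potential of $1_\Om\big(f(p_n)-\av f\big)(t)$, and put $Y_n=w(\na^2\phi_n)$. Along a further subsequence, $(p_n,\na u_n,Y_n)$ generates a Young measure that extends the previous one. We call the new variable $Y$.

\begin{Lemma}\label{flux}
Almost everywhere in $Q$, we have $\av Y=0$ and
\begin{equation}\label{f1}
\nu\av{w\cdot Y}=\nu\av{D(f-\av f)}=\av{\xi f}-p\av f .
\end{equation}
If $r\ge2$ and $f(p_n)^r$ is equi-integrable, then also
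\begin{equation}\label{f2}
\av{|Y|^r}^{2/r}\le18^{\,r-2}\av{|f-\av f|^r}^{2/r}.
\end{equation}
\end{Lemma}

\begin{proof}
Put $\mathbb T_n=\bS(\na u_n)-p_n\mathbb I$, which is bounded in $L^{r_0}(Q)$.

\emph{Step 1.} Let $y_n$ be vector fields supported in a fixed compact subset of $Q$, uniformly Lipschitz in $(t,x)$, and tending uniformly to zero. We claim that $\IQ\mathbb T_n:\na y_n\to0$. The momentum equation gives
$$\IQ\mathbb T_n:\na y_n=\IQ u_n\cdot(\rho_n\partial_t+J_n\cdot\na)y_n .$$
Replace the factor $u_n$ on the right by a smooth field $v$. By the continuity equation, the new integral equals $-\IQ y_n\cdot(\rho_n\partial_t+J_n\cdot\na)v$, which tends to zero. The error is at most $C\|\sqrt{\rho_n}(u_n-v)\|_{L^2(Q)}$, and by \eqref{conv} this tends to $C\|\sqrt\rho(u-v)\|_{L^2(Q)}$. The last quantity can be made arbitrarily small, which proves the claim.

\emph{Step 2.} We extend Step 1 by Lipschitz truncation, in the spirit of \cite{CDM}. Let $s=1/\beta=2r_0'$. The sequence $f(p_n)$ is slow and bounded in $L^\infty L^s$. So, along a subsequence, $f(p_n)(t)\rightharpoonup\av f(t)$ for a.e.\ $t$. Therefore $\phi_n(t)\to0$ in $C^1(\overline\Om)$, boundedly in $t$, and $\na^2\phi_n$ is bounded in $L^\infty L^s$. In particular $\av Y=0$.

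By Proposition \ref{papp} and \eqref{small}, $\partial_t(1_\Om f(p_n))$ is the sum of a bounded measure and the divergence of a field bounded in some $L^r$ with $r>1$. Hence $\partial_t\na\phi_n$ is a bounded measure in $Q$.

Fix $\varphi\in C_c^\infty(Q)$ and put $z_n=\varphi\na\phi_n$. Choose $\delta_n\to0$ with $|\{|z_n|>\delta_n\}|\to0$. Recall that a function in $BV(\R^3)$ is $CL$-Lipschitz, up to a null set, on the set where the maximal function of its derivative is at most $L$ \cite[Theorem 5.34]{AFP}. Apply this to $z_n$ in the variables $(L^{s-1}t,x)$, with $L\ge1$. By the maximal inequalities, the exceptional set has measure at most $CL^{-s}$ in the original variables.

Add $\{|z_n|>\delta_n\}$ to the exceptional set, and extend $z_n$ from the complement as a Lipschitz function. Truncate the components at height $\delta_n$, and multiply by a cutoff equal to $1$ on $\operatorname{supp}\varphi$. For fixed $L$, the resulting fields $y_n$ are as in Step 1, and they satisfy
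$$|\na y_n|\le CL,\qquad\limsup_n|\{y_n\ne z_n\}|\le CL^{-s}.$$
By H\"older's inequality,
$$\limsup_n\Big|\IQ\mathbb T_n:\na z_n\Big|\le CL^{1-s/r_0'}=C/L .$$
Letting $L\to\infty$ gives $\mathbb T_n:\na^2\phi_n\to0$ in distributions. These products are equi-integrable, so \eqref{split} yields
$$\mu\av{w\cdot Y}+\eta\av{D(f-\av f)}=\av{\xi(f-\av f)} .$$

\emph{Step 3.} With summation over repeated indices,
$$w(\na u_n)\cdot Y_n-\Dv u_n\,\Delta\phi_n=2\partial_i\big(\partial_j\phi_n\,\partial_ju_n^i-\partial_i\phi_n\Dv u_n\big).$$
The right-hand side tends to zero in distributions. Hence $\av{w\cdot Y}=\av{D(f-\av f)}$, and \eqref{f1} follows.

Finally, apply Lemma \ref{beur} to $\Delta(\varphi\phi_n)$ and integrate in time. All terms with derivatives of $\varphi$ tend to zero in $L^r$. We obtain
$$\IQ|\varphi|^r\av{|Y|^r}\le18^{r(r-2)/2}\IQ|\varphi|^r\av{|f-\av f|^r}.$$
Since $\varphi$ is arbitrary, this is \eqref{f2}.
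\end{proof}

Every function in $C_c^2([0,\infty))$ is a difference of two bounded members of $\cB$. Using \eqref{f1} for a countable family of them, we find that the conditional expectation of $D$ given $\xi$ is, a.e.\ in $Q$,
\begin{equation}\label{cond}
\widehat D(\xi)=\frac{\xi+F}\nu,\qquad F:=\nu\Dv u-p\in L^1(Q).
\end{equation}

\subsection{Thermal energy inequality}

We want to let $b$ approach the identity in \eqref{mean}. The following functions are designed for this purpose. Since $a\le1/3$ and $\log19<3$, we can fix $\sigma\in(0,1)$ so small that
\begin{equation}\label{sigma}
a(1+\sigma)(19^\sigma-1)\le\sigma .
\end{equation}
Then fix an integer $l$ with $1/(1+l\sigma)\le\beta$, and put $\omega(y)=(1+y^\sigma)^l$. Define $g$ and $b$ on $[0,\infty)$ by
$$\xi=g(\xi)\,\omega(19g(\xi)),\qquad b'(\xi)=\frac1{\omega(g(\xi))},\qquad b(0)=0 .$$
The function $g$ is the inverse of an increasing convex function, so $g$ and $b$ are both increasing and concave. Both grow like $\xi^{1/(1+l\sigma)}$ and belong to $\cB$. Also $g'(0)=b'(0)=1$.

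\begin{Lemma}\label{ode}
We have $0\le g\le\xi b'\le b\le\xi$ and $b-\xi b'\ge a(\xi b'-g)$.
\end{Lemma}

\begin{proof}
Use $y=g(\xi)$ as the variable, and set
$$e(y)=\frac{y^\sigma}{1+y^\sigma},\qquad c=19^\sigma-1,\qquad U(y)=\frac{\omega(19y)}{\omega(y)}=(1+ce)^l .$$
Then $\xi b'=yU\ge y$, and the first chain of inequalities follows. Next,
$$\frac d{dy}(b-\xi b')=\frac{\xi\,\omega'}{\omega^2}=l\sigma eU,\qquad\frac d{dy}(\xi b'-g)=U-1+yU'.$$
We have $U-1\le lceU$. Since $ye'\le\sigma e$, we also have $yU'\le lc\sigma eU$. By \eqref{sigma}, the first derivative is at least $a$ times the second. Both functions vanish at $y=0$.
\end{proof}

For $k\in\mathbb N$ put $b_k(\xi)=kb(\xi/k)$, $g_k(\xi)=kg(\xi/k)$, and $\omega_k=1/b_k'=\omega(g_k/k)$. Lemma \ref{ode} is invariant under this scaling. As $k\to\infty$, we have $b_k\to\xi$, $g_k\to\xi$ and $\omega_k\to1$ pointwise, with $1\le\omega_k\le C(1+\xi)$.

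\begin{Proposition}\label{key}
Almost everywhere in $Q$,
\begin{gather}
\cN(b_k)\ge-C\av{b_k}(|F|+p)\quad\text{with $C$ independent of $k$},\label{k1}\\
\liminf_{k\to\infty}\cN(b_k)\ge(\ga-1)\big(\bS(\na u):\na u-p\Dv u\big).\label{k2}
\end{gather}
\end{Proposition}

\begin{proof}
We first estimate the shear heating. Apply Lemma \ref{flux} with $f=g_k$, and write $\bar g=\av{g_k}$. For $r=2+i\sigma$ with $0\le i\le l$, we have $g_k^r\le C_k(1+\xi)^{1+\beta}$, and $1+\beta<r_0$. So \eqref{f2} is available for these $r$. It gives $\av{|Y|^2}\le\av{g_k^2}-\bar g^2$.

Define $\tau>0$ by $1+\tau=(19/18)^\sigma$. For $i\ge1$, H\"older's inequality, \eqref{f2}, and the bound $|g_k-\bar g|^r\le g_k^r+\bar g^r$ give
$$(1+\tau)\av{|Y|^2g_k^{i\sigma}}\le19^{i\sigma}\big(\av{g_k^{2+i\sigma}}+\bar g^{2+i\sigma}\big).$$
Multiply by $\binom li k^{-i\sigma}$ and sum over $i\ge1$. Recall that $g_k\,\omega(19g_k/k)=\xi$. By Jensen's inequality, $\bar g\,\omega(19\bar g/k)\le p$. Therefore
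\begin{equation}\label{YY}
\av{|Y|^2}+(1+\tau)\av{(\omega_k-1)|Y|^2}\le\av{\xi g_k}+p\bar g-2\bar g^2 .
\end{equation}

For any $W\in\R^2$,
$$b_k'|w|^2\ge2w\cdot(Y/\nu+W)-\omega_k|Y/\nu+W|^2 .$$
Write $\omega_k=1+(\omega_k-1)$. In the second part, use
$$|Y/\nu+W|^2\le(1+\tau)|Y|^2/\nu^2+(1+1/\tau)|W|^2.$$
Take expectations and use $\av Y=0$, \eqref{f1} and \eqref{YY}. This gives
\begin{equation}\label{shear}
\nu^2\av{b_k'|w|^2}\ge\av{\xi g_k}-3p\bar g+2\bar g^2+\nu^2\Theta_k(W),
\end{equation}
where
$$\Theta_k(W)=2\av w\cdot W-|W|^2-(1+1/\tau)\av{\omega_k-1}|W|^2 .$$

The remaining terms of $\cN(b_k)$ are handled by \eqref{cond}:
$$\nu^2\av{b_k'D^2}\ge\av{b_k'(\xi+F)^2},\qquad\nu\av{(b_k-\ga\xi b_k')D}=\av{(b_k-\ga\xi b_k')(\xi+F)} .$$
All these expectations are finite a.e., since $\av{\xi^{1+\beta}}<\infty$. Note that $(\ga-1)\eta/\nu=\ga-1-a$. Adding the three estimates, we obtain
$$\nu\cN(b_k)\ge\big\langle\xi\big(b_k-\xi b_k'-a(\xi b_k'-g_k)\big)\big\rangle+\mathcal R_k(W),$$
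where
\begin{align*}
\mathcal R_k(W)={}&F\av{b_k-\ga\xi b_k'}+(\ga-1-a)\big(2F\av{\xi b_k'}+F^2\av{b_k'}\big)\\
&+a(2\bar g^2-3p\bar g)+a\nu^2\Theta_k(W).
\end{align*}
The first term contains all the expressions that are quadratic in $\xi$ in the limit. By Lemma \ref{ode} it is nonnegative, so $\nu\cN(b_k)\ge\mathcal R_k(W)$.

The choice $W=0$ gives \eqref{k1}. For $W=\av w$, dominated convergence shows that $\mathcal R_k(W)$ tends to
$$-(\ga-1)Fp+(\ga-1-a)(2Fp+F^2)-ap^2+a\nu^2|\av w|^2 .$$
Since $F+p=\nu\Dv u$, this equals $\nu(\ga-1)\big(\mu|\av w|^2+\eta(\Dv u)^2-p\Dv u\big)$. By \eqref{split}, this proves \eqref{k2}.
\end{proof}

We can now prove \eqref{d1}. Put $B_k=\av{b_k}\in L^\infty L^{1/\beta}$. Extend $B_k$, $u$ and $\cN(b_k)$ by zero outside $\Om$. For $t<0$, set $B_k=b_k(p_0)$, $u=0$ and $\cN(b_k)=0$. Then \eqref{mean} holds in $(-\infty,T)\times\R^2$.

Since $\beta+1/q\le1$, the commutator lemma of DiPerna and Lions \cite{DL} gives
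$$\partial_t[B_k]_h+\Dv([B_k]_hu)\ge[\cN(b_k)]_h+r_h,\qquad r_h\to0\text{ in }L^1_{\rm loc}.$$
All terms except the time derivative are locally integrable functions. After a mollification in time, we may therefore multiply by $\Gamma'([B_k]_h)\ge0$. Letting $h\to0$, we obtain
$$\Gamma(B_k)_t+\Dv(\Gamma(B_k)u)\ge\big(\Gamma(B_k)-B_k\Gamma'(B_k)\big)\Dv u+\Gamma'(B_k)\,\cN(b_k)$$
with datum $\Gamma(b_k(p_0))$.

As $k\to\infty$, $B_k\to p$ a.e. Since $\Gamma'$ has compact support, \eqref{k1} bounds the last term below by the integrable function $-C(|F|+p)$. Fatou's lemma and \eqref{k2} give \eqref{d1}.

\subsection{Entropy inequality}

The function $p^{1/\ga}\Dv u$ is not known to be integrable, so \eqref{d2} does not follow from \eqref{d1} alone. We also use \eqref{mean} at large pressures.

Fix $0<\delta\le1$ and put $\zeta(\xi)=(\delta+\xi)^{1/\ga}$. Then $0\le\zeta-\ga\xi\zeta'\le\delta^{1/\ga}$. Let $\chi$ be smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define
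$$\alpha_k(\xi)=\int_0^\xi\zeta'(y)\Big(1-\chi\Big(\frac{\log(1+y)}k\Big)\Big)dy,\qquad V_k=\alpha_k-\ga\xi\alpha_k'.$$
Each $V_k$ is bounded, $V_k\to0$ pointwise, and $|V_k'|\le C(1+\xi)^{1/\ga-1}$ uniformly in $k$. For a large constant $C_1$, the function $\alpha_k+C_1\zeta/k$ is concave and belongs to $\cB$. It tends to zero pointwise and is dominated by $C\zeta$. Insert it in \eqref{mean} and discard the heating term. For every nonnegative $\varphi\in C_c^1([0,T)\times\overline\Om)$, we get
\begin{equation}\label{tail}
\limsup_{k\to\infty}\IQ\varphi\av{V_kD}\le0 .
\end{equation}

By \eqref{cond},
$$\av{V_kD}-V_k(p)\Dv u=\av{(V_k(\xi)-V_k(p))\widehat D},\qquad\xi-p=\nu(\widehat D-\Dv u).$$
Moreover, $|V_k(\xi)-V_k(p)|\le C|\xi-p|(1+\max\{\xi,p\})^{1/\ga-1}$. Hence
$$|(V_k(\xi)-V_k(p))\widehat D|\le C\big((1+\xi)^{1/\ga-1}\widehat D^2+(1+p)^{1/\ga-1}(\Dv u)^2\big).$$
Since $\eta>0$, the expectation of the right-hand side is at most $C\Sigma$, which is integrable by \eqref{Sig}. By dominated convergence, \eqref{tail} remains true with $V_k(p)\Dv u$ in place of $\av{V_kD}$.

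Now take $\Gamma=\zeta-\alpha_k$ in \eqref{d1}, so that $\Gamma-\ga\xi\Gamma'=\zeta-\ga\xi\zeta'-V_k$. Letting $k\to\infty$, we find
$$\zeta(p)_t+\Dv(\zeta(p)u)\ge-\delta^{1/\ga}|\Dv u|+(\ga-1)\zeta'(p)\,\bS:\na u$$
with datum $\zeta(p_0)$. Finally let $\delta\to0$, using monotone convergence in the last term. This gives \eqref{d2}, and Theorem \ref{mt} is proved.

\end{document}
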